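\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newenvironment{Proof}{\noindent\textbf{Proof.} }{\hfill$\blacksquare$\bigskip}

\newcommand{\eps}{\varepsilon}
\newcommand{\Rand}{\mathcal{F}_{n,m,k}}
\newcommand{\Unif}{\mathcal{U}_{n,m,k}}
\newcommand{\Plant}{\mathcal{P}_{n,m,k}}
\newcommand{\XOR}{\mathrm{XOR}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\E}{\mathbb{E}}

\title{On the hardness of finding a satisfying assignment\\ in planted $k$-CNF formulas of constant density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

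\begin{abstract}
The simplest way to generate a satisfiable $k$-CNF formula is to fix a random assignment and to draw clauses uniformly among those that it satisfies. Such planted formulas are easy once the density (the clause-variable ratio) is a sufficiently large constant. Their complexity at constant densities closer to the satisfiability threshold, which is about $2^k\ln 2$, has remained open. We show that they are hard under a standard cryptographic assumption, the hardness of random 3-XOR equations with inverse polynomial noise. For every large constant $k$ and every density from $(1+0.99^k)2^k\ln 2$ up to $2^{1.002k}$, polynomial size circuits find a satisfying assignment only with negligible probability. Thus uniform planting yields a one-way function, even though the formula is exactly satisfiable and the signs of each variable are biased towards its planted value. Under a subexponential version of the assumption we also obtain hardness for uniformly random satisfiable formulas with $k=\Theta(\log n)$, at densities down to $(1-n^{-\gamma})2^k\ln 2$ for any $\gamma>0$.
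\end{abstract}

\section{Introduction}

Three distributions over $k$-CNF formulas with $m$ clauses and $n$ variables dominate the study of satisfiability on average. The first, $\Rand$, is uniform over all such formulas. The second, $\Unif$, is uniform over the satisfiable ones. In the \emph{planted distribution} $\Plant$ one picks a uniformly random assignment $\varphi$, and then $m$ distinct clauses uniformly among the $(2^k-1)\binom nk$ clauses that $\varphi$ satisfies. We call $m/n$ the \emph{density}. A formula from $\Rand$ stops being satisfiable at density $2^k\ln2-O(1)$, and this threshold is now known exactly \cite{DSS,AV}.

Satisfying assignments can be found efficiently at both ends of the density scale. For $\Rand$ this is so up to density about $2^k\ln k/k$ \cite{Fix}. For $\Plant$ and $\Unif$ it is so when the density is a sufficiently large constant \cite{Flaxman,FMV,CKV}. Feige, Flaxman and Vilenchik \cite{FFV} studied the densities between the threshold and these large constants. They showed that from density $(1+0.99^k)2^k\ln 2$ on, the satisfying assignments of a typical satisfiable formula all lie in one small Hamming ball. They also noted that no algorithm was known in this range, and expressed the hope that the simple geometry would help in finding one.

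Let us recall the evidence for hardness. For $\Rand$ there are geometric barriers \cite{ACO} and lower bounds for restricted classes of algorithms, such as low degree polynomials \cite{BHuang}. For planted formulas, work on hardness has concentrated on \emph{quiet} plantings, in which the clause distribution is designed to show no correlation with single variables or pairs of variables \cite{FPV,Quiet}. Uniform planting does have such correlations, and it is usually presented as the example to avoid. Known reductions go from planted formulas to noisy parity equations \cite{FPV,BHLM}, or between different versions of noisy linear equations \cite{BBTV,BHarb}. We know of no earlier reduction from a standard hard problem to any of the three distributions with $k$ and $m/n$ constant.

Our starting point is the following problem, denoted $\XOR(N,\theta)$. A secret $s\in\{0,1\}^N$ is chosen uniformly. We are given $\lceil N^{1+\theta}\rceil$ independent equations. Each consists of a uniformly random triple $(i,j,l)$ of distinct indices and the bit $s_i\oplus s_j\oplus s_l$, flipped with probability $N^{-\theta}$. The goal is to output $s$.

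\begin{assumption}\label{ass:poly}
For some $\theta\in(0,1)$, every family of polynomial size circuits solves $\XOR(N,\theta)$ with negligible probability.\footnote{A probability is \emph{negligible} if it is eventually smaller than every inverse polynomial.}
\end{assumption}

This is the sparse learning parity with noise assumption, which goes back to Alekhnovich \cite{Alekh}. Applebaum, Barak and Wigderson \cite{ABW} based public key encryption on the version with about $N^{1.4}$ equations and noise $N^{-0.2}$. The assumption becomes weaker as $\theta$ decreases, and any $\theta>0$ suffices for us. Our main result is the following.

\begin{theorem}\label{thm:main}
Under Assumption \ref{ass:poly} there is $k_0$ such that the following holds for every constant $k\ge k_0$. If
$$(1+0.99^k)2^k\ln 2\;\le\; m/n\;\le\; 2^{1.002k},$$
then every family of polynomial size circuits finds a satisfying assignment of a formula from $\Plant$ with negligible probability.
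\end{theorem}

A few remarks may help to place this result.
\begin{enumerate}
\item It concerns the distribution $\Plant$ itself, with no noise and no modified clause weights. It says that the procedure which generates a planted formula is a one-way function.
\item The hard range starts at the very density from which \cite{FFV} prove that the diameter is small, and it extends above the threshold by a factor exponential in $k$. So for planted formulas the words ``sufficiently large constant'' in the algorithmic results cannot be removed.
\item We prove that it is hard even to get within Hamming distance $n/k^2$ of $\varphi$. A majority vote over the signs of each variable achieves this at density $4^k$, by a Chernoff bound. Hence for this task the exponent $1.002$, which we did not optimize, cannot be raised to $2$.
\item The reduction is non-uniform, which is why the assumption refers to circuits. The constant $k_0$ depends on $\theta$ and is large.
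\end{enumerate}

When $k$ grows with $n$, the reduction also reaches the other two distributions. For this we use the subexponential form of the assumption.

\begin{assumption}\label{ass:sub}
For every $\eps>0$ there is $\theta\in(0,1)$ such that every family of polynomial size circuits solves $\XOR(N,\theta)$ with probability less than $\exp(-N^{1-\eps})$ for all large $N$.
\end{assumption}

\begin{theorem}\label{thm:uniform}
Let $k=\Theta(\log n)$, fix $\gamma>0$, and let $(1-n^{-\gamma})2^k\ln 2\le m/n\le 2^k\log n$. Under Assumption \ref{ass:sub}, every family of polynomial size circuits finds a satisfying assignment of a formula from $\Unif$, and hence also from $\Rand$, with negligible probability.
\end{theorem}

For constant $k$ we do not obtain hardness of $\Unif$ or $\Rand$. Section \ref{sec:uniform} explains where the argument stops.

\subsection{Techniques}

A planted clause is a parity equation in disguise. Choose a random nonempty set of positions, and then random literals such that an odd number of those in the set are true. The result is a uniformly random satisfied clause. The connection between clauses and parities is familiar from Feige's work \cite{Feige}. Two obstacles prevent us from using it directly.

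The first is noise. Wrong equations give violated clauses, and we cannot afford even one. Bundling several equations into one constraint makes violations rare, as in \cite{Daniely}. But if the equations are disjoint, it also suppresses clauses with a single true literal, and then the distribution is wrong. We use \emph{stars}, which are many equations through a common variable. To combine the pieces correctly we encode clause distributions by polynomials in one variable (Section \ref{sec:relating}). We then write the polynomial of a planted clause exactly as a positive combination of star polynomials (Section \ref{sec:clauses}).

The second obstacle is that the planted formula contains information on single variables and on pairs. Equations on three variables cannot supply it. Nor can it be ignored, since it amounts to a linear number of bits. In Section \ref{sec:planted} we separate this information from the rest and show that it can be fully accounted for by disclosing a small fraction of the variables and the sums of some disjoint pairs. The remaining bits are then exactly uniform, and they become the secret of the XOR instance. The main tool is the Gaussian decomposition of an Ising measure into product measures, as used by Bauerschmidt and Bodineau \cite{BB}. Replacing side information by a few fixed bits is an idea from cryptography \cite{Unruh}; here the replacement has to be exact.

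Section \ref{sec:proof} assembles the reduction and proves Theorem \ref{thm:main}.

\section{Relating clauses and parity equations}\label{sec:relating}

Fix an assignment $\varphi$ to a set $V$ of variables. A \emph{tuple} of length $\ell$ is a list of $\ell$ literals over $V$, with repetitions allowed. Its \emph{pattern} $y\in\{0,1\}^\ell$ lists their truth values under $\varphi$. For $S\subseteq[\ell]$ let $\chi_S(y)=(-1)^{\sum_{i\in S}y_i}$. The \emph{polynomial} of a function $f=\sum_S\hat f(S)\chi_S$ is $\sum_S\hat f(S)X^{|S|}$. It does not change when $f$ is averaged over permutations of the positions, and it determines $f$ if $f$ is symmetric.

\begin{definition}
Let $Q\ne0$ be the polynomial of a symmetric function $f\ge0$ on $\{0,1\}^\ell$. A \emph{$Q$-tuple} of length $\ell$ has independent uniform variables, and a pattern which is independent of them and has law proportional to $f$.
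\end{definition}

Two rules follow from the definition. A $(Q+Q')$-tuple is a mixture of a $Q$-tuple and a $Q'$-tuple, with weights proportional to $Q(0)$ and $Q'(0)$. Concatenating independent $Q$- and $Q'$-tuples and shuffling the positions gives a $QQ'$-tuple. A uniformly random satisfied tuple of length $w$ is a $P_w$-tuple, where
\begin{equation}\label{eq:P}
P_w=1-\Big(\frac{1+X}2\Big)^w=2^{-w}\sum_{j=1}^w\binom wj(1-X^j).
\end{equation}
Note that $Q(1)=f(0,\dots,0)$. So $Q(1)=0$ says that the tuple is always satisfied.

The \emph{oracle} with noise $\eta$ answers a query $v\in V$ with two independent uniform variables $u,u'$ and the bit $\varphi_v\oplus\varphi_u\oplus\varphi_{u'}$, flipped with probability $\eta$. All answers are independent. Put $\rho=1-2\eta$. A \emph{sampler} of length $\ell$ is a randomized procedure that outputs a tuple of length $\ell$. It has access to the oracle but not to $\varphi$. It makes at most $\ell$ queries, and it queries each fixed variable at most $\ell/|V|$ times in expectation.

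Let $\cK_\ell$ consist of $0$ and all $Q$ for which some sampler outputs a $Q$-tuple of length $\ell$, whatever $\varphi$ is. By the two rules, $\cK_\ell$ is a convex cone and $\cK_\ell\cK_{\ell'}\subseteq\cK_{\ell+\ell'}$. Also $1\in\cK_\ell$ and $\cK_\ell\subseteq\cK_{\ell+1}$, since uniform literals need no queries. Let $\cR=\mathbb R[X^3,X^4,X^5]$ be the ring of polynomials with no $X$ or $X^2$ term. We write $\|B\|$ for the sum of the absolute values of the coefficients of $B$.

\begin{lemma}\label{lem:basic}
\begin{itemize}
\item[(a)] If $j\ge3$ and $|c|\le\rho^j$ then $1+cX^j\in\cK_j$.
\item[(b)] If $B\in\cR$, $\deg B\le\ell$, $\|B\|\le\mu/2$ and $\rho^\ell\ge1/2$, then $\mu+B\in\cK_\ell$.
\item[(c)] Split at most $\ell$ positions into blocks of size at least $3$. Let $h$ be a function of the block parities with values in $[c,1]$, where $c\ge\rho^{-\ell}-1$. Then the polynomial of $h$ is in $\cK_\ell$.
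\item[(d)] For $d\ge1$ the \emph{star polynomial}
$$Z_d=\frac{1+X}2(1-\rho X^2)^d+\frac{1-X}2(1+\rho X^2)^d$$
lies in $\cR\cap\cK_{2d+1}$, and $Z_d(0)=1$, $Z_d(1)=(2\eta)^d$.
\end{itemize}
\end{lemma}
\begin{Proof}
Query a uniform variable, then query the last variable returned, and so on, $j-2$ times in all. Add up the equations, so that the variables queried in the later steps cancel (this is the resolution step of \cite{BHarb}). We get $j$ independent uniform variables and their parity, with an independent error $e$ such that $\E(-1)^e=\rho^{j-2}$. Now pick a \emph{claimed} parity. Choose the signs of the $j$ literals uniformly, subject to the pattern having this parity if $e=0$. The pattern is then uniform given its parity, which is the claimed one plus $e$. A suitably biased claim gives (a). Part (b) follows because $\mu+B$ is a nonnegative combination of $1$ and the polynomials $1\pm X^j/2$ with $3\le j\le\ell$.

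For (c) do the same in each block. Let $\mathcal N$ be the noise operator which maps the law of the claimed parities to the law of the true ones. On a block of size $j$ its inverse is $I+(\rho^{2-j}-1)(I-\E)$, where $\E$ averages over that bit. The operator $I-\E$ has norm $1$ on $L^\infty$. So $\|\mathcal N^{-1}h-h\|_\infty\le\rho^{-\ell}-1\le c$ and $\mathcal N^{-1}h\ge0$. Draw the claimed parities from the law proportional to $\mathcal N^{-1}h$.

For (d) query the same uniform variable $d$ times. Choose the $2d+1$ signs uniformly, subject to each of the $d$ triples $S_i$ having claimed parity $1$. The pattern has law proportional to $\prod_i(1-\rho\chi_{S_i})$. The polynomial of this function is $\sum_i\binom di(-\rho)^iX^{2i+(i\bmod2)}=Z_d$.
\end{Proof}

All our samplers are built from these by the two rules. Each of them makes its random choices in advance, and then computes its output from the answers in polynomial time.

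\section{Clauses from noisy equations}\label{sec:clauses}

Throughout this section $D$ is a fixed odd integer, and constants may depend on $D$. We show that tuples which are close to planted clauses can be sampled with error of order $\eta^D$ rather than $\eta$.

\begin{proposition}\label{prop:sampler}
There is $w_0$ such that the following holds for $w\ge w_0$ and $\eta\le w^{-4}$. Let $Q\in\cR$ be the polynomial of a nonnegative symmetric function on $\{0,1\}^w$, with $Q(1)=0$ and $\|Q-P_w\|\le w^{-4}$. Then there is a sampler of length $w$ whose output law is at least $1-2(2\eta)^D$ times the law of a $Q$-tuple.
\end{proposition}

We work with the two shifted stars
$$A_1=Z_D-Z_D(1),\qquad A_2=Z_{D+1}-Z_{D+1}(1),$$
and put $\ell_1=2D+1$, $\ell_2=2D+3$ and $a_i=A_i/(1-X)$. The leading terms of $A_1$ and $A_2$ are $-\rho^DX^{\ell_1}$ and $\rho^{D+1}X^{\ell_2-1}$. At $\eta=0$,
$$a_1=\tfrac12(1+X)^2(1-X^2)^{D-1}+\tfrac12(1+X^2)^D,\qquad a_2-(1-X^2)a_1=X^2(1+X^2)^D.$$
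So at $\eta=0$ both $a_i$ are positive on $[-1,1]$. They are also coprime, because $a_1$ does not vanish at $0$ or $\pm\sqrt{-1}$. By continuity of the resultant, for all small $\eta\ge0$ there are polynomials $s_1,s_2$ of bounded degree and norm with $s_1a_1+s_2a_2=1$.

\begin{lemma}\label{lem:division}
There is a constant $C$ such that for all small $\eta\ge0$ and all $\ell\ge C$ the following holds. Every $H\in\cR$ with $\deg H\le\ell$ and $H(1)=0$ can be written as $A_1B_1+A_2B_2$, where $B_i\in\cR$, $\deg B_i\le\ell-\ell_i$ and $\|B_i\|\le C\ell\|H\|$.
\end{lemma}
\begin{Proof}
Let $L=\ell_2+\max_i\deg s_i$. Cancel the coefficients of $X^\ell,\dots,X^{\ell-L+1}$ in turn, by subtracting multiples of $X^jA_1$ with $3\le j\le\ell-\ell_1$. Then cancel the constant term with a multiple of $A_1$. This takes a bounded number of steps, so the multipliers and the remainder $H'$ have norm $O(\|H\|)$. The remainder has degree at most $\ell-L$, is divisible by $X^3$ and vanishes at $1$. Write $H'=(1-X)G$. The coefficients of $G$ are partial sums of those of $H'$, so $\|G\|\le\ell\|H'\|$ and $X^3$ divides $G$. Finally $H'=A_1(s_1G)+A_2(s_2G)$, and each $s_iG$ lies in $\cR$ and has degree at most $\ell-\ell_2$.
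\end{Proof}

The multipliers in Lemma \ref{lem:division} need not be positive. The next lemma finds positive ones for a short parity constraint.

\begin{lemma}\label{lem:short}
There are constants $\ell_*$ and $\mu>0$ such that for all small $\eta$ and $r\in\{3,5,7\}$ we have $1-X^r=A_1B_1+A_2B_2$ with $B_i-\mu\in\cK_{\ell_*}$.
\end{lemma}
\begin{Proof}
We first claim that if $B\in\cR$ is positive on $[-1,1]$, then there is $\ell$ such that $B\in\cK_\ell$ for all small $\eta$. Write $B=\Phi(X^3,X^4,X^5)$ for a polynomial $\Phi(U_3,U_4,U_5)$. The zero set of $(U_4^3-U_3^4)^2+(U_5^3-U_3^5)^2$ in $[-1,1]^3$ is the curve $\{(x^3,x^4,x^5):|x|\le1\}$. Adding a large multiple of this polynomial to $\Phi$ does not change $B$, and by compactness it makes $\Phi$ positive on $[-1,1]^3$. Then $\Phi$ is positive on $[-1/c,1/c]^3$ for some $c<1$. A polynomial that is positive on a box is a nonnegative combination of products of the affine functions which define the box (Bernstein's theorem; see \cite{Handelman}). So $B$ is a nonnegative combination of products of the polynomials $1\pm cX^j$, $j=3,4,5$. The claim follows from Lemma \ref{lem:basic}(a).

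Now take $A_i$ and $a_i$ at $\eta=0$. Lemma \ref{lem:division} gives $B_1^0,B_2^0\in\cR$ with $1-X^r=A_1B_1^0+A_2B_2^0$. For any $q=c(1-X)+X^3q'$, with $c$ real and $q'$ a polynomial, the pair
$$B_1=B_1^0+qa_2,\qquad B_2=B_2^0-qa_1$$
is another solution in $\cR$. By the Stone--Weierstrass theorem such $q$ are dense in $C[-1,1]$. Since $r$ is odd, $\psi=(1+X+\dots+X^{r-1})/(a_1+a_2)$ is positive on $[-1,1]$. The continuous function $q=(\psi-B_1^0)/a_2$ would give $B_1=B_2=\psi$. Approximating it, we get a solution in $\cR$ with $B_i\ge3\mu$ on $[-1,1]$ for some $\mu>0$. By the claim, $B_i-2\mu\in\cK_\ell$ for some $\ell$ and all small $\eta$.

For small $\eta>0$ keep these $B_i$. The difference $1-X^r-A_1B_1-A_2B_2$ lies in $\cR$, vanishes at $1$, and has bounded degree and norm $O(\eta)$. By Lemma \ref{lem:division} it equals $A_1B_1'+A_2B_2'$, where the $B_i'\in\cR$ have bounded degree and norm $O(\eta)$. By Lemma \ref{lem:basic}(b), $(B_i-2\mu)+(\mu+B_i')\in\cK_{\ell_*}$ for a suitable $\ell_*$. So the multipliers $B_i+B_i'$ are as required.
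\end{Proof}

\begin{Proof}(Proposition \ref{prop:sampler})
Let $\pi_j=2^{-w}\binom wj$ for $0.4w\le j\le0.6w$, and $\pi_j=0$ otherwise. Put $P^\circ=\sum_j\pi_j(1-X^j)$. By (\ref{eq:P}), $\|P^\circ-P_w\|=e^{-\Omega(w)}$. We first represent $P^\circ$ with some room to spare.

Fix $r\in\{3,5,7\}$ and let $b=\lfloor w/4\rfloor$. Consider one block of size $r$ and $b$ blocks of size $3$, with parities $z_0$ and $z_1,\dots,z_b$. For a uniformly random $t$-subset $L_t$ of $[b]$, define
$$h(z)=\sum_t\pi_{r+3t}\;\E\Big[1-(-1)^{z_0+\sum_{i\in L_t}z_i}\Big].$$
Only $t$ with $0.5\le t/b\le0.81$ contribute. The polynomial of $h$ is $\sum_t\pi_{r+3t}(1-X^{r+3t})$, and the three values of $r$ together give $P^\circ$. Each residue class modulo $6$ has $\pi$-mass $1/6+o(1)$ as $w$ grows. In particular $h\le1$, and clearly $h(0)=0$.

We check that $h(z)\ge1/20$ for $z\ne0$. If $z_1=\dots=z_b$, the bracket equals $2$ for all $t$ of at least one parity, so $h(z)\ge1/4$. Otherwise take $i,i'\in[b]$ with $z_i\ne z_{i'}$. With probability at least $2\cdot0.81\cdot0.19>0.3$ the set $L_t$ contains exactly one of them, and given this the exponent is a uniform bit. So $h(z)\ge0.1-o(1)$.

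Let $z^i$ be $z$ with coordinate $i$ set to $1$, and let $|z|$ be the number of ones in $z$. Then
$$h(z)=\sum_{i=0}^bz_i\,h_i(z),\qquad h_i(z)=h(z^i)/|z^i|.$$
The function $h_i$ does not depend on block $i$. Its values lie in $[2c,1]$, where $c=1/(40w)$. By Lemma \ref{lem:basic}(c), its polynomial $H_i$ satisfies $H_i-c\in\cK_{\lfloor0.8w\rfloor}$. The polynomial of $z_ih_i$ is $\frac12(1-X^{r_i})H_i$, where $r_i$ is the size of block $i$. Substitute Lemma \ref{lem:short} for each $1-X^{r_i}$ and sum over $i$ and $r$. For large $w$ this gives
$$P^\circ=A_1B_1+A_2B_2,\qquad B_i-\mu c/2\in\cK_{w-\ell_2}.$$

The difference $Q-P^\circ$ lies in $\cR$, vanishes at $1$ and has norm at most $2w^{-4}$. By Lemma \ref{lem:division} it equals $A_1B_1'+A_2B_2'$ with $\deg B_i'\le w-\ell_i$ and $\|B_i'\|\le2Cw^{-3}\le\mu c/4$. By Lemma \ref{lem:basic}(b), $C_i=B_i+B_i'$ lies in $\cK_{w-\ell_i}$. Therefore
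$$Z_DC_1+Z_{D+1}C_2=Q+E,\qquad E=(2\eta)^DC_1+(2\eta)^{D+1}C_2,$$
and both $Q+E$ and $E$ lie in $\cK_w$. Since $A_i(0)\ge1/2$, we have $C_1(0)+C_2(0)\le2Q(0)$, and so $E(0)\le2(2\eta)^DQ(0)$. The sampler for $Q+E$ is the one we want, by the mixture rule.
\end{Proof}

\section{The planted setting}\label{sec:planted}

Fix $w_0$, which we may assume is larger than any absolute constant that we need. Let $k$ be large in terms of $w_0$, let $n$ be large, and let $\Lambda$ be a number with
\begin{equation}\label{eq:range}
k\le\Lambda\le\min\{e^{k/500},\log^2n\},\qquad n\le m\le\Lambda2^kn/4 .
\end{equation}
Let $\varphi$ be a uniform assignment to $n$ variables, and let $F'$ be a list of $2m$ independent $P_k$-tuples, which we call clauses. The next proposition describes the advice that the reduction receives.

\begin{proposition}\label{prop:advice}
There is a random variable $\Pi$, defined jointly with $\varphi$ and $F'$, which specifies
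\begin{itemize}
\item a set $I$ of variables, partitioned into $N$ classes of size $1$ or $2$;
\item the values of $\varphi$ outside $I$, and $\varphi_u\oplus\varphi_v$ for each class $\{u,v\}$;
\item all of $F'$, except for one \emph{hidden tuple} of literals in each of certain clauses.
\end{itemize}
Conditionally on $\Pi$ the following hold.
\begin{itemize}
\item[(i)] The restriction of $\varphi$ to $I$ is uniform subject to the specified sums.
\item[(ii)] Given $\varphi$, the hidden tuples are independent. Each is a $Q$-tuple over $I$ of length $w>w_0$, where $w$ and $Q\in\cR$ are determined by $\Pi$. Either $\|Q-1\|\le w^{-4}$, or else $Q(1)=0$ and $\|Q-P_w\|\le w^{-4}$.
\end{itemize}
Except with probability $\exp(-n/\Lambda^{233})$, we have $N\ge n/k$ and there are at most $\Lambda^{502}n$ hidden tuples.
\end{proposition}

We begin with the lemma that disposes of information on single variables and pairs. A \emph{hint} of strength $\beta$ is a $(1-\beta X)$-tuple of length $1$ or a $(1-\beta X^2)$-tuple of length $2$.

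\begin{lemma}\label{lem:hints}
Let $\varphi$ be uniform on a set $V_0$ of at most $n$ variables. Suppose we see independent hints of fixed strengths $\beta_e\le1/2$, with $\sum_e\beta_e^2\le\tau n$ and $\tau\le1$. Then there is a random set $R'\subseteq V_0$ such that, given the hints, $R'$ and $\varphi|_{R'}$, the remaining values of $\varphi$ are uniform. Moreover $|R'|=O(\tau^{1/4}n)$ except with probability $4\exp(-\tau^{1/4}n)$.
\end{lemma}
\begin{Proof}
Put $\sigma_v=(-1)^{\varphi_v}$. A hint on $u,v$ multiplies the posterior by a constant times $\exp(J_e\sigma_u\sigma_v)$, where $J_e=\pm\operatorname{artanh}\beta_e$ is determined by its signs. A hint on $v$ multiplies it by a constant times $\exp(J_e\sigma_v)$. So the posterior is proportional to $\exp(h\cdot\sigma+\frac12\sigma^TJ\sigma)$, with $J$ symmetric and zero on the diagonal.

Condition on $\sigma$ and on the variables of the hints. For sign vectors $x,x'$, both $h\cdot x$ and $x^TJx'$ are sums of independent terms. The term of hint $e$ is bounded by $4\beta_e$ and has mean at most $4\beta_e^2$. Hoeffding's inequality and a union bound show that, except with probability $2e^{-n}$,
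$$\|h\|_1\le14\sqrt\tau\,n,\qquad\max_{x,x'}x^TJx'\le14\sqrt\tau\,n .$$

Choose a diagonal matrix $\Delta$ of least trace such that $M=J+\Delta$ is positive semidefinite. By semidefinite duality, $\operatorname{tr}\Delta$ is the maximum of $-\sum_{u,v}J_{uv}\langle p_u,p_v\rangle$ over unit vectors $p_v$. By Grothendieck's inequality \cite{AN} this is at most $2\max x^TJx'$. As $\Delta$ has nonnegative entries, on the above event $x^TMx'\le42\sqrt\tau\,n$ for all $x,x'$.

Now observe also $\xi=M\sigma+\zeta$, where $\zeta$ is a fresh centered Gaussian vector with covariance $M$. The density of $\xi$ relative to the law of $\zeta$ is $\exp(\xi\cdot\sigma-\frac12\sigma^TM\sigma)$, also when $M$ is singular. Since $\sigma^T\Delta\sigma$ is constant, the new posterior is proportional to $\exp((h+\xi)\cdot\sigma)$. Each $x\cdot\zeta$ has variance at most $42\sqrt\tau\,n$, so by a union bound $\|\zeta\|_1\le13\tau^{1/4}n$ except with probability $e^{-n}$. Hence $\|h+\xi\|_1=O(\tau^{1/4}n)$.

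The new posterior is a product measure, and it can be generated as follows. Independently for each $v$, with probability $|\tanh(h_v+\xi_v)|$ put $v$ in $R'$ and let $\sigma_v$ be the sign of $h_v+\xi_v$. Otherwise let $\sigma_v$ be uniform. We draw $R'$ from its conditional law given $\sigma$ in this experiment. The values outside $R'$ are then uniform, and the Chernoff bound gives the size of $R'$.
\end{Proof}

\begin{Proof}(Proposition \ref{prop:advice})
We disclose information in stages, and $\Pi$ is everything disclosed.

\medskip\noindent\emph{Stage 1: restricting the variables.}
Let $V_0$ consist of the first $n_0=\lceil500n\ln\Lambda/k\rceil$ variables, and put $\delta=n_0/n\le1$. Then
\begin{equation}\label{eq:delta}
(1-\delta/2)^k\le\Lambda^{-250},\qquad(1+\delta)^k\le2\Lambda^{500}.
\end{equation}
Disclose $\varphi$ outside $V_0$ and all literals outside $V_0$. If a clause has a true literal outside $V_0$, then its literals in $V_0$ are uniform and independent of $\varphi$, and we disclose them too. Call the other clauses \emph{relevant}. What is left of a relevant clause is a $P_w$-tuple over $V_0$, and we call $w$ its \emph{width}. With $b_w=\binom kw\delta^w(1-\delta)^{k-w}$, the expected number of relevant clauses of width $w$ is
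\begin{equation}\label{eq:count}
2m\,b_w\frac{2^w-1}{2^k-1}\le\Lambda n\,b_w(2^w-1).
\end{equation}
By (\ref{eq:delta}) and the Chernoff bound, there are at most $\Lambda^{502}n$ relevant clauses except with probability $2^{-n}$. Call a relevant clause \emph{short} if $w<8w_0$, and \emph{long} otherwise.

\medskip\noindent\emph{Stage 2: splitting off the hints.}
For $w\ge8w_0$ let
$$G=\sum_{j\ge3}\binom{w-2}j(1-X^j),\quad g=G(0),\quad\kappa=w^{-5},\quad\beta_1=\frac w{\kappa g},\quad\beta_2=\frac{\binom w2}{\kappa g}.$$
Then $g\ge2^{w-3}$ and $\beta_1,\beta_2\le4w^72^{-w}\le1/2$. We can write
\begin{equation}\label{eq:split}
2^wP_w=\kappa(1-\beta_1X)G+\kappa(1-\beta_2X^2)G+\sum_{j=3}^wu_j\binom wj(1-X^j).
\end{equation}
Indeed, after the first two terms are subtracted, what remains has no $X$ or $X^2$ term and vanishes at $1$. The numbers $\binom{w-2}j$, $\binom{w-2}{j-1}$ and $\binom{w-2}{j-2}$ are at most $\binom wj$, so comparing coefficients gives $|u_j-1|\le2\kappa+w^2/g\le3w^{-5}$.

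By (\ref{eq:split}), a long clause is of one of three kinds: a hint of length $1$, a uniform literal and a $G$-tuple; a hint of length $2$ and a $G$-tuple; or a tuple whose polynomial is the last sum. Disclose the kind, the positions of the parts, and the uniform literal if there is one. Call the last part the \emph{body}. A body of length $\ell\in\{w-2,w\}$ is generated as follows. Choose a set $S\subseteq[\ell]$ with $|S|\ge3$, its \emph{witness}, with probability proportional to $u_{|S|}$ (for $G$ all $u_j$ are $1$). Then choose uniform literals subject to an odd number of those in $S$ being true.

Put $\tau=\Lambda^{-232}$. By (\ref{eq:delta}) and (\ref{eq:count}), the sum of the squared strengths of the hints has expectation at most
$$16k^{14}\Lambda n\sum_wb_w2^{-w}\le16\Lambda^{-235}n .$$
Likewise the expected number of short clauses is at most $4^{8w_0}\Lambda^{-249}n$. By the Chernoff bound, each of these two quantities is at most $\tau n$ except with probability $2^{-\tau n}$.

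So far $\varphi|_{V_0}$ is independent of everything disclosed. Disclose the hints, and the set $R'$ of Lemma \ref{lem:hints} with its values. (The construction of $R'$ makes sense for all strengths; only the bound on its size uses $\tau$.) Then disclose the short clauses and the values of their variables. Let $R_0$ be the set of variables of $V_0$ disclosed by now, and let $t=\lceil\Lambda^{-56}n\rceil$. Outside the exceptional events, $|R_0|=O(\Lambda^{-58}n)\le t/10$. In all cases $\varphi$ is still uniform on $V_0\setminus R_0$, and given $\varphi$ the bodies are still independent with the law described above.

\medskip\noindent\emph{Stage 3: closing the disclosed set.}
A witness that meets $R_0$ may again act on only one or two undisclosed variables. Starting from $R=R_0$, we therefore add variables to $R$ one at a time. A position is \emph{open} if its variable is not in $R$. As long as possible, add the first $v\notin R$ to which one of these rules applies:
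\begin{enumerate}
\item $v$ occupies the only open position of a witness;
\item $v$ occupies at least two positions in witnesses that have exactly two open positions each;
\item $v$ occurs in a body with at most $w_0$ open positions.
\end{enumerate}
Call a body \emph{exposed} if it has at most $w_0$ open positions, or if its witness has at most two. For the final $R$, disclose $R$, $\varphi|_R$, the exposed bodies with their witnesses, and all literals over $R$. Put $I=V_0\setminus R$. The open positions of each unexposed body form a hidden tuple.

When no rule applies, the witness of an exposed body has either no open position or exactly two. The resulting pairs consist of distinct variables, and different pairs are disjoint. These pairs and the remaining singletons of $I$ are the classes. As a function of $\varphi|_I$, the likelihood of an exposed body is either constant or a multiple of the indicator of one value of $\varphi_u\oplus\varphi_v$, where $\{u,v\}$ is its pair.

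The rules consult only bodies that are exposed at that moment, and an exposed body stays exposed. So once the exposed bodies are given, the only condition on each of the other bodies is that it is unexposed for the final $R$. Thus these bodies remain independent given $\varphi$. For each of them, the probability of being unexposed and showing its given literals over $R$ does not depend on $\varphi|_I$. This proves (i) and the independence in (ii).

Consider an unexposed body of length $\ell$ with $w$ open positions, and let $y$ be the pattern of the other positions. Summing over the possible witnesses, its hidden tuple is a $Q$-tuple over $I$ with
$$Q=2^{-\ell}\sum_{S_1}\ \sum_{|S_2|\ge3}u_{|S_1|+|S_2|}\big(1-\chi_{S_1}(y)X^{|S_2|}\big).$$
Here $S_2$ ranges over sets of open positions and $S_1$ over sets of the other positions. Clearly $Q\in\cR$, and $Q(1)=0$ if $y=0$. Replacing each $u_j$ by $1$ and allowing $|S_2|\le2$ changes $Q$ by at most $6\ell^{-5}+2w^22^{-w}\le w^{-4}$ in norm. It turns $Q$ into $P_w$ if $y=0$, and into $1$ otherwise. This proves (ii).

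\medskip\noindent\emph{The closure is small.}
For any set $R$, give each body the score $\max\{0,2-o\}$, where $o$ is the number of open positions of its witness. Add $2w_0$ if the body has at most $w_0$ open positions. Let $\omega(R)$ be the total score, which is increasing in $R$.

Suppose that the process has made $t$ steps, $t_i$ of them by rule $i$. A step by rule 1 raises the first part of the score by at least $1$, and a step by rule 2 raises it by at least $2$. Also, each step by rule 1 closes a different witness, which then scores $2$. So the first part is at least
$$\max\{t_1+2t_2,\,2t_1\}\ge\tfrac23(t_1+2t_2)+\tfrac13(2t_1)=\tfrac43(t_1+t_2).$$
One body accounts for at most $w_0$ steps by rule 3, so the second part is at least $2t_3$. Hence, if $|R_0|\le t/10$, some set $R$ of size $r=\lfloor1.1t\rfloor$ has $\omega(R)\ge4t/3$.

We bound the probability of this last event with no conditioning. Fix $R\subseteq V_0$ of size $r$, and put $p=r/n_0\le\Lambda^{-54}$ and $z=p^{-0.9}$. The clauses are independent, so $\E z^{\omega(R)}\le e^\Sigma$, where $\Sigma$ is the expected sum of $z^{\text{score}}-1$ over the bodies. By (\ref{eq:count}) and (\ref{eq:split}), the expected number of witnesses of size $j$ is at most $2\Lambda n\binom kj\delta^j\le2\Lambda n_0k^j/j!$. So bodies with more than $w_0$ open positions contribute to $\Sigma$ at most
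$$2\Lambda n_0\sum_{j\ge3}\frac{k^j}{j!}\big(jp^{j-1}z+p^jz^2\big)\le2\Lambda^4n_0p^{1.1}\le t/2 .$$
The expected number of clauses of width $w$ is at most $\Lambda n_0(2k)^w$. The body of such a clause has at most $w_0$ open positions with probability at most $2^wp^{w-2-w_0}$, and its score is at most $2w_0+2$. So the remaining bodies contribute at most
$$\Lambda n_0\sum_{w\ge8w_0}(4k)^wp^{w-3w_0-4}\le\Lambda n_0\sum_{w\ge8w_0}p^{w/4}\le t/2 .$$
By Markov's inequality and a union bound over $R$, the probability in question is at most
$$(e/p)^{1.1t}\,p^{1.2t}\,e^t\le e^{-t}.$$
Outside all exceptional events, $|R|\le r\le n_0/2$, so $N\ge n_0/4\ge n/k$. The probabilities of these events add up to less than $\exp(-n/\Lambda^{233})$.
\end{Proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first state the reduction, which involves no unproved assumption.

\begin{proposition}\label{prop:reduction}
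For every $\theta\in(0,1)$ there is $k_0$ such that the following holds when $k\ge k_0$, $n$ is large and (\ref{eq:range}) is satisfied. Suppose that a circuit $\mathcal A$, given a formula from $\Plant$, outputs an assignment within distance $n/k^2$ of the planted one with probability $p\ge\exp(-n/\Lambda^{240})$. Then for some $N\in[n/k,n]$ there is a circuit of size $|\mathcal A|+\mathrm{poly}(n,m)$ that solves $\XOR(N,\theta)$ with probability at least $p^{4k}\exp(-\Lambda^{510})$.
\end{proposition}
\begin{Proof}
Fix an odd $D\ge2/\theta$, and take $w_0$ from Proposition \ref{prop:sampler}.

\medskip\noindent\emph{Fixing the advice.}
Delete from $F'$ the clauses that repeat a variable or repeat an earlier clause, and keep the first $m$ that remain. Given the past, each clause is deleted with probability at most $n^{-1/2}$. So $m$ clauses remain except with probability $4^mn^{-m/2}\le e^{-n}$. Given that they do, by symmetry these clauses and $\varphi$ have the planted distribution. We run $\mathcal A$ on them. By averaging, some value of $\Pi$ satisfies the size bounds of Proposition \ref{prop:advice} and gives $\mathcal A$ conditional success probability at least $p/2$. Fix this value. It determines $N$, and we put $\eta=N^{-\theta}$.

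\medskip\noindent\emph{Generating the formula.}
Identify the $N$ classes with the bits of the secret $s$. Define $\varphi$ on $I$ by giving the first member of each class the corresponding bit of $s$, and using the specified sum for the second member. By (i) this is the correct conditional law. Suppose for now that we have the oracle with noise $\eta$ for $\varphi|_I$. By (ii), each hidden tuple has a sampler, given by Lemma \ref{lem:basic}(b) or by Proposition \ref{prop:sampler}. Running them independently gives a formula whose law is at least
$$\big(1-2(2\eta)^D\big)^{\Lambda^{502}n}\ge1/2$$
times the correct one. So $\mathcal A$ succeeds with probability at least $p/4$.

\medskip\noindent\emph{Simulating the oracle.}
We use the first half of the equations. In each equation choose, independently for each of its three classes, the first or the second member with probability $1/2$. Discard the equation if a chosen member does not exist. Otherwise rewrite it as an equation on the chosen members, and put it in the queue of the first of them. Given the queue lengths, the entries in the queue of $v$ are independent oracle answers to $v$, conditioned on the three variables lying in different classes. Each equation enters a given queue with probability at least $1/(8N)$. So each queue has expected length at least $2L$, where $L=N^\theta/48$.

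To answer a query $v$, draw $u,u'\in I$ uniformly. If $v,u,u'$ lie in different classes and the queue of $v$ is not empty, return its next entry instead. Otherwise return $u,u'$ and \emph{guess} the bit by tossing a coin. Consider the ideal run, in which every guess is replaced by a true noisy parity. In that run the oracle is perfect. If it has $Y$ guesses, the real run agrees with it with conditional probability $2^{-Y}$.

Let $q_v$ be the number of queries to $v$ in the ideal run. Then $Y\le Y_1+Y_2+Y_3$, where $Y_1$ counts the draws with two variables in one class, $Y_2=\sum_v\max\{0,q_v-L\}$, and $Y_3$ is $L$ times the number of queues shorter than $L$. Put $b=\Lambda^{507}+k\ln(32/p)$.

There are at most $\Lambda^{503}n$ queries, and each contributes to $Y_1$ with conditional probability at most $6k/n$. Hence $\Pr[Y_1>b]\le2^{-b}$.

If $Y_2>b$, then some set $U$ receives more than $b+L|U|$ queries. The number of queries to a fixed $U$, divided by $k$, is a sum over the samplers of independent variables in $[0,1]$. Its mean is at most $\Lambda^{503}|U|$. The exponential moment bound, summed over $U$, gives
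$$\Pr[Y_2>b]\le e^{-b/k}\big(1+e^{2\Lambda^{503}-L/k}\big)^n\le2e^{-b/k}.$$

If $Y_3>b$, then some $r=\lfloor b/L\rfloor+1$ queues have total length less than $rL$. By the Chernoff bound this has probability at most $n^re^{-rL/4}\le e^{-b/8}$.

Altogether $\Pr[Y>3b]\le4e^{-b/k}\le p/8$. So in the real run $\mathcal A$ succeeds with probability at least $2^{-3b}p/8$.

\medskip\noindent\emph{Recovering the secret.}
When $\mathcal A$ succeeds, its output gives a vector $\hat s$ that differs from $s$ in at most $n/k^2\le N/k$ places. The second half of the equations is independent of $\hat s$. Each of them casts a vote on its first variable, using $\hat s$ for the other two, and the vote is wrong with probability at most $1/10$. Each variable expects $\Omega(N^\theta)$ votes, so the majorities give $s$ exactly with probability at least $1/2$. The overall success probability is at least $2^{-3b}p/16\ge p^{4k}\exp(-\Lambda^{510})$. Finally, fix all internal random choices by averaging.
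\end{Proof}

It remains to compare an arbitrary satisfying assignment with the planted one. This is the first moment calculation of \cite[Section 3]{FFV}, which we repeat in the form that we need.

\begin{lemma}\label{lem:first}
Let $k$ be large, let $m=a2^kn$, and draw a formula from $\Plant$.
\begin{itemize}
\item[(a)] If $k$ is constant and $a\ge(1+0.99^k)\ln2$, then with probability $1-e^{-\Omega(n)}$ all satisfying assignments are within distance $n/k^2$ of the planted one.
\item[(b)] If $a\ge(1-\lambda)\ln2$ with $0\le\lambda\le0.1$, then the expected number $W$ of satisfying assignments is at most $(n+1)\exp((\lambda+0.9^k)n)$.
\end{itemize}
\end{lemma}
\begin{Proof}
An assignment at distance $xn$ from $\varphi$ violates at least a fraction $2^{-k}(1-(1-x)^k)$ of the clauses that $\varphi$ satisfies. So the expected number of satisfying assignments at this distance is at most $e^{ng(x)}$, where
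$$g(x)=H(x)-a\big(1-(1-x)^k\big)$$
and $H$ is the entropy in nats. In both cases $a\ge0.6$. For $x\le1/k$ we have $g(x)\le x(\ln(e/x)-0.3k)$. This is at most $e^{-0.3k}$, and it is at most $-1/(4k)$ when $x\ge1/k^2$. For $1/k\le x\le0.1$ we have $g(x)\le0.33-0.6(1-1/e)<-0.04$. For $x\ge0.1$ we have $g(x)\le\ln2-a(1-0.9^k)$, which is negative in case (a) and at most $\lambda+0.9^k$ in case (b). Now sum over the distances.
\end{Proof}

\begin{Proof}(Theorem \ref{thm:main})
Take $\theta$ from Assumption \ref{ass:poly}. For large $k$, the constant $\Lambda=4\cdot2^{0.002k}$ satisfies (\ref{eq:range}) for all large $n$. Suppose that polynomial size circuits find a satisfying assignment with probability at least $n^{-c}$ for infinitely many $n$. By Lemma \ref{lem:first}(a), they get within distance $n/k^2$ of $\varphi$ with probability at least $n^{-c}/2$. Proposition \ref{prop:reduction} then gives, for infinitely many $N$, polynomial size circuits that solve $\XOR(N,\theta)$ with probability $N^{-O(1)}$. This contradicts the assumption.
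\end{Proof}

\section{Moving to the uniform distribution}\label{sec:uniform}

Let $T$ be the expected number of satisfying assignments of a formula from $\Unif$. We use two facts from \cite[Lemma 3 and its proof]{FFV}. First, the planted pair $(\varphi,F)$ is uniform over all pairs of a formula and one of its satisfying assignments. Second, $T\le W$, which follows from the Cauchy--Schwarz inequality. A similar passage between random and planted formulas is used for algorithmic purposes in \cite{Vyas}.

\medskip
\begin{Proof}(Theorem \ref{thm:uniform})
The number of pairs is $T$ times the number of satisfiable formulas. Every formula that a circuit $\mathcal A$ solves gives exactly one pair with $\mathcal A(F)=\varphi$. Hence
\begin{equation}\label{eq:transfer}
\Pr_{\Plant}[\mathcal A(F)=\varphi]=\frac1T\,\Pr_{\Unif}[\mathcal A(F)\text{ satisfies }F].
\end{equation}
By Lemma \ref{lem:first}(b) with $\lambda=n^{-\gamma}$, there is $\eps>0$ such that $T\le W\le\exp(n^{1-2\eps})$ for large $n$. Take $\theta$ from Assumption \ref{ass:sub} for this $\eps$, and let $\Lambda=\log^2n$, so that (\ref{eq:range}) holds.

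Suppose that polynomial size circuits succeed on $\Unif$ with inverse polynomial probability for infinitely many $n$. By (\ref{eq:transfer}) they recover the planted assignment with probability $p\ge\exp(-2n^{1-2\eps})$. Since $m$ is polynomial in $n$, Proposition \ref{prop:reduction} gives polynomial size circuits that solve $\XOR(N,\theta)$ with probability at least
$$p^{4k}\exp(-\Lambda^{510})\ge\exp(-N^{1-\eps}),$$
a contradiction. Finally, the success probability on $\Rand$ is at most the one on $\Unif$.
\end{Proof}

When $k-\log_2n\to\infty$, Frieze and Wormald \cite{FW} locate the satisfiability threshold at $(1\pm\omega/n)2^k\ln2$, for any $\omega\to\infty$. So for such $k$ and $\gamma<1$, the range of Theorem \ref{thm:uniform} begins below the threshold.

Two questions remain open. The first is whether $\Unif$ is hard for constant $k$. There $T$ is exponentially large, because a small constant fraction of the variables can be flipped freely. Equation (\ref{eq:transfer}) then loses a factor $e^{\Omega(n)}$. An exponential hardness assumption cannot make up for this, in view of the recent subexponential algorithms for fixed width satisfiability \cite{ETH1,ETH2}. A reduction would have to reproduce the weighting of formulas by the inverse of their number of solutions much more precisely.

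The second question is whether planted formulas stay hard up to density $4^k/\mathrm{poly}(k)$, which would match the majority vote. Our method stops earlier because each variable lies in about $2^{-k}(m/n)\,\mathrm{poly}(k)$ witnesses of size three. The closure in Stage 3 stays small only if the fraction of disclosed variables is well below the inverse of this number.

\end{document}
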